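\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\lt}{\mathfrak t}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\JJ}{\mathcal J}
\newcommand{\UU}{\mathcal U}
\newcommand{\dl}{\,d\log}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\Large\bf Painlev\'e equations on the moduli spaces of del Pezzo surfaces:\\[3pt] irregular systems of exceptional type, coalescing eigenvalues,\\[3pt] Painlev\'e property and irreducibility}\\[10pt]
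Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:} We attach to $n=5,6,7,8$ points of the projective plane a non-autonomous Hamiltonian system, which is to del Pezzo surfaces what the sixth Painlev\'e equation PVI is to four points of a line. Its phase space is the minimal nilpotent orbit of type $D_5,E_6,E_7,E_8$, reduced by the maximal torus. For $n=5$ it is a Garnier system. For $n=6,7,8$ it has order $10,20,42$ and $4,6,8$ independent variables. In the first part of the paper we prove that the system is Frobenius integrable on the whole moduli space of marked del Pezzo surfaces, and that it is Cremona invariant. In the second part we prove that it has the Painlev\'e property and that its general solution is irreducible. Finally, we show that PVI and the Garnier systems give particular solutions, and that on a cuspidal cubic the system becomes the isomonodromy condition of the irregular system $dY/dz=(U+V/z)Y$ of exceptional type.

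\section{Introduction}

The most general of the Painlev\'e equations is the sixth one, PVI:
\[
y''=\frac12\Bigl(\frac1y+\frac1{y-1}+\frac1{y-x}\Bigr)y'^2-\Bigl(\frac1x+\frac1{x-1}+\frac1{y-x}\Bigr)y'
+\frac{y(y-1)(y-x)}{x^2(x-1)^2}\Bigl(a_1+\frac{a_2x}{y^2}+\frac{a_3(x-1)}{(y-1)^2}+\frac{a_4x(x-1)}{(y-x)^2}\Bigr).
\]
Its variable $x$ is the cross-ratio of four points of a line. For $m$ points $t_1,\dots,t_m$ one has the Schlesinger equations
\begin{equation}\label{schl}
dA_j=\sum_{k\ne j}[A_k,A_j]\dl(t_j-t_k).
\end{equation}
When $A_j\in\mathfrak{sl}_2$ and $\sum A_j=0$, they are equivalent to PVI for $m=4$ and to a Garnier system for $m>4$. Three facts give PVI its place among special functions. It is a Hamiltonian system attached to a moduli space. Its solutions are meromorphic on the universal covering of that space (the \emph{Painlev\'e property}, see \cite{Mal,Miw}). Its general solution is irreducible (see \cite{CL}).

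PVI is also the isomonodromy condition of a $3\times3$ irregular system
\begin{equation}\label{irr}
\frac{dY}{dz}=\Bigl(U+\frac Vz\Bigr)Y,
\end{equation}
with $U$ diagonal and $V$ taken up to diagonal conjugation \cite{Har,Dub,Maz}. Degano and Guzzetti \cite{DG} argued that this second description has advantages of its own. They expressed the monodromy invariants of PVI through the Stokes matrices of \eqref{irr}, and computed them at coalescing eigenvalues of $U$ by the method of \cite{CDG}.

A further advantage of \eqref{irr} is that it makes sense in any simple Lie algebra $\g$, with $U$ in a Cartan subalgebra. Boalch \cite{Boa} defined its Stokes data in this generality, and found the deformation equations
\begin{equation}\label{boalch}
dV=\Bigl[\,\sum_{\alpha}V_\alpha E_\alpha\dl\alpha(U),\,V\Bigr],
\end{equation}
where $V_\alpha E_\alpha$ is the component of $V$ along the root $\alpha$. It is natural to ask which transcendents arise when $\g$ is exceptional, and what their proper independent variables are. The theory of generic systems does not apply directly. For instance, $U$ has repeated eigenvalues in every non-trivial representation of $E_8$, and further eigenvalues coalesce on hyperplanes where \eqref{boalch} is regular.

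We answer these questions for the smallest non-zero adjoint orbit. The proper independent variables are the moduli of del Pezzo surfaces, and the three facts recalled above for PVI remain true.

\subsubsection*{Results}

{\bf (1)} Let $p=(p_1,\dots,p_n)$ be points of the plane in general position, $5\le n\le8$. Their moduli space $M_n$ is that of marked del Pezzo surfaces of degree $9-n$. General position means that certain determinants $\Delta_\alpha(p)$ do not vanish. They express that three points lie on a line, six on a conic, or eight on a cubic singular at one of them, and they are indexed by a subset $R^>$ of a root system of type $D_5,E_6,E_7,E_8$. For $V$ in the minimal nilpotent orbit $\OO$ of the corresponding Lie algebra, we introduce the system
\begin{equation}\label{main}
dV=\Bigl[\,\sum_{\alpha\in R^>}(V_\alpha E_\alpha+V_{-\alpha}E_{-\alpha})\dl\Delta_\alpha(p),\,V\Bigr].
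\end{equation}
{\bf Theorem \ref{T1}} states that \eqref{main} is Frobenius integrable, that modulo the maximal torus $T$ it is defined on $M_n$, and that it is invariant under the Cremona action of the Weyl group. The Cartan component $\theta$ of $V$ is constant and supplies $n$ parameters. The order of the system, for fixed $\theta$ and modulo $T$, is as follows.
\begin{center}
\begin{tabular}{|c|c|l|c|c|c|}
\hline
$n$&$\g$&surfaces&$\dim M_n$&$\dim\OO$&order\\ \hline
5&$D_5$&intersections of two quadrics&2&14&4\\
6&$E_6$&cubic surfaces&4&22&10\\
7&$E_7$&degree two&6&34&20\\
8&$E_8$&degree one&8&58&42\\ \hline
\end{tabular}
\end{center}

{\bf (2)} {\bf Theorem \ref{T2}} is the Painlev\'e property: for all parameters and all initial values, every $T$-invariant polynomial in $V$ is meromorphic on the universal covering of $M_n$. We embed a pull-back of \eqref{main} into a large Schlesinger system. This introduces many spurious coalescences, which we remove all at once by varying the initial value and applying Levi's extension theorem.

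{\bf (3)} {\bf Theorem \ref{T3}} is irreducibility: the system and its variational equations of all orders have no algebraic first integrals, apart from $\theta$ and the symplectic form. In the language of \cite{Mal2}, the Galois groupoid is the full symplectic one for very general $\theta$. In particular, the system does not decompose algebraically into systems of lower order.

{\bf (4)} In Section \ref{S5} we identify the known equations inside \eqref{main}. Projection from one of the points gives particular solutions governed by PVI and by Garnier systems. If the points lie on a cuspidal cubic, \eqref{main} becomes \eqref{boalch}. Thus for $E_6$ the system \eqref{boalch} on $\OO$ has one time too many. For $E_8$ it has one too few, and \eqref{main} provides the missing deformation.

\medskip
We rely on several earlier ideas. The description of $M_n$ by root systems and by points on a cubic is classical \cite{DO,CvGL}. Hacking, Keel and Tevelev \cite{HKT} identified the units on $M_n$, $n\le7$, with the linear relations among the squares of the roots. The starting point of this paper is that these squares also occur in the quadratic equations of the minimal orbit, whose quantization is Joseph's ideal \cite{Jos}. On a nodal cubic our Hamiltonian is a classical analogue of the trigonometric Casimir connection \cite{TL}, and the passage to a Fuchsian system is a variant of Harnad's duality \cite{Har}. Autonomous quantum Hamiltonians on minimal orbits are studied in \cite{Q}. Painlev\'e-type equations with $E_n$ symmetry appear in \cite{Sak,FS}, but there the Weyl group is affine and the time is discrete or one-dimensional. To our knowledge, \eqref{main} has not been considered before for $n\ge6$.

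We do not construct B\"acklund transformations that translate $\theta$, and for $n=8$ we do not describe the space of monodromy data.

\section{Points of the plane as deformation parameters}\label{S2}

Fix $n\in\{5,6,7,8\}$. The integral vectors
\[
\alpha=m_0e_0-m_1e_1-\dots-m_ne_n,\qquad \sum_{i\ge1}m_i=3m_0,\qquad\sum_{i\ge1}m_i^2=m_0^2+2,
\]
form a root system $R$ of type $D_5,E_6,E_7,E_8$, with Weyl group $W$ \cite{DO}. The roots with $m_0=0$ are the $e_i-e_j$. The set $R^>$ of roots with $m_0>0$ consists of
\[
e_0-e_i-e_j-e_k,\qquad 2e_0-e_{i_1}-\dots-e_{i_6}\quad(n\ge6),\qquad 3e_0-e_i-\sum_{j=1}^8e_j\quad(n=8).
\]
As positive roots we take $R_+=R^>\cup\{e_i-e_j,\ i<j\}$.

Let $\alpha\in R^>$ and $p\in(\C^3)^n$. Send a ternary form of degree $m_0$ to its values at the $p_i$ with $m_i=1$ and, if some $m_i=2$, to its three partial derivatives at that $p_i$. This linear map has size $3$, $6$ or $10$, and $\Delta_\alpha(p)$ is its determinant. For $g\in GL_3$ and $c_i\in\C^*$,
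\begin{equation}\label{weight}
\Delta_\alpha(c_1gp_1,\dots,c_ngp_n)=(\det g)^{m_0^2}\prod_ic_i^{m_0m_i}\;\Delta_\alpha(p).
\end{equation}
Let $\UU\subset(\C^3)^n$ be the set where no $\Delta_\alpha$ vanishes, and $M_n=\UU/(GL_3\times(\C^*)^n)$. We identify $M_n$ with the slice of $\UU$ where $p_1,p_2,p_3$ are the standard basis, $p_4=(1,1,1)$, and the other $p_j$ have last coordinate $1$. The group $W$ acts on $M_n$. It is generated by the permutations of the points and by the quadratic transformation centred at $p_1,p_2,p_3$.

Let $\g$ be the simple Lie algebra with root system $R$, let $G$ be its adjoint group, and $T\subset G$ the maximal torus. We identify the Cartan subalgebra $\lt$ with $\C^n$ by $\alpha(u)=\sum_{i\ge1}m_iu_i$. Normalize the invariant form so that $(\alpha,\alpha)=2$. Choose root vectors with $(E_\alpha,E_{-\alpha})=1$, so that $H_\alpha=[E_\alpha,E_{-\alpha}]$ is the coroot. Write
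\[
V=\theta+\sum_{\alpha\in R}V_\alpha E_\alpha,\quad\theta\in\lt,\qquad h_\alpha=V_\alpha V_{-\alpha},\qquad\theta(X)=(\theta,X).
\]
For $0\le i\le n$, let $\theta_i=\theta(X_i)$, where $X_i\in\lt$ is defined by $\alpha(X_i)=m_i$. Finally, $\OO$ is the $G$-orbit of a root vector. It is connected, stable under scalar multiplication, and spans $\g$.

\begin{lemma}\label{quad}
For $V\in\OO$, $Z\in\g$ and $X,Y\in\lt$,
\begin{equation}\label{min}
[V,[V,Z]]=-2(V,Z)V,\qquad\qquad\sum_{\alpha\in R_+}\alpha(X)\alpha(Y)\,h_\alpha=-\theta(X)\theta(Y).
\end{equation}
In particular,
\begin{equation}\label{hij}
\sum_{\alpha\in R^>}m_im_j\,h_\alpha=h_{e_i-e_j}-\theta_i\theta_j\qquad(1\le i<j\le n).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to check the first identity for $V=E_\alpha$. Both sides vanish on $\lt$ and on all root vectors except $E_{-\alpha}$, where they equal $-2E_\alpha$. Now put $Z=X$ and pair with $Y$. The left side becomes $-([V,X],[V,Y])=2\sum_{R_+}\alpha(X)\alpha(Y)h_\alpha$, which proves the second identity. For \eqref{hij}, note that $m_im_j$ equals $-1$ on $e_i-e_j$ and vanishes on the other positive roots with $m_0=0$.
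\end{proof}

A function $f$ on $\OO$ has Hamiltonian vector field $\xi_f(V)=[\nabla f,V]$, and $\{f,f'\}=\xi_ff'$. Let $\Omega=\sum f_k\omega_k$, where the $f_k$ are $T$-invariant polynomials and the $\omega_k$ are closed $1$-forms on some base. It defines the system $dV=\sum\xi_{f_k}(V)\,\omega_k$. This system preserves $\theta$, and it is Frobenius integrable if
\[
\mathcal K(\Omega):=\sum_{k,l}\{f_k,f_l\}\,\omega_k\wedge\omega_l
\]
vanishes on $\OO$. We write $\Omega\equiv\Omega'$ if the coefficients of $\Omega-\Omega'$ are polynomials in $\theta$. Such polynomials Poisson commute with $T$-invariant functions, and their flows are tangent to the $T$-orbits. Hence equivalent forms have the same $\mathcal K$, and give the same evolution of $T$-invariant functions.

Since $\nabla h_\alpha=V_\alpha E_\alpha+V_{-\alpha}E_{-\alpha}$, system \eqref{main} corresponds to
\begin{equation}\label{Omega}
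\Omega=\sum_{\alpha\in R^>}h_\alpha\dl\Delta_\alpha .
\end{equation}

\begin{theorem}\label{T1}
\leavevmode
\begin{itemize}
\item[(i)] The form \eqref{Omega} is equivalent to the pull-back of its restriction to $M_n$. Thus, modulo $T$, system \eqref{main} is defined on $M_n$.
\item[(ii)] $\mathcal K(\Omega)=0$. Thus \eqref{main} is Frobenius integrable on $\UU\times\OO$.
\item[(iii)] Modulo $T$, the system is invariant under the simultaneous action of $W$ on $M_n$ and on $\OO/T$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{T1}}

\subsubsection{Step 1. Projective invariance}

Replace $p_i$ by $c_igp_i$, where $g$ and $c_i$ depend on $p$. The exponents in \eqref{weight} are quadratic functions of $\alpha$ which vanish when $m_0=0$. By Lemma \ref{quad}, $\Omega$ changes by $-\theta_0^2\dl\det g-\sum_i\theta_0\theta_i\dl c_i$. This proves (i).

\subsubsection{Step 2. Restriction to a nodal cubic}

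Put $s(v)=2\sinh(v/2)$. The vector
\[
q(v)=\bigl(e^{-v/2},\ e^{v/2},\ e^{-3v/2}-e^{3v/2}\bigr)
\]
parametrizes the smooth locus of the nodal cubic $F:=z_1z_2z_3-z_1^3+z_2^3=0$. Let $\mathbf q(u)=(q(u_1),\dots,q(u_n))$.

\begin{lemma}\label{det}
For $\alpha\in R^>$ there is a constant $C_\alpha\ne0$ such that
\[
\Delta_\alpha(\mathbf q(u))=C_\alpha\,s(\alpha(u))\prod_{i<j}s(u_i-u_j)^{m_im_j}.
\]
\end{lemma}

\begin{proof}
Let $l=3m_0$. The forms of degree $m_0$ restrict along $q$ to a space of dimension $l$, with basis
\[
e^{-lv/2}+(-1)^le^{lv/2},\qquad e^{kv},\quad k=1-\tfrac l2,\ 2-\tfrac l2,\ \dots,\ \tfrac l2-1 .
\]
By Vandermonde's formula, the determinant of this basis at $v_1,\dots,v_l$ is
\begin{equation}\label{frob}
\pm\,s(v_1+\dots+v_l)\prod_{i<j}s(v_i-v_j).
\end{equation}
This settles $m_0=1,2$, where restriction is injective.

Let $m_0=3$ and $m_i=2$. Replace the partial derivatives at $q(u_i)$ by the derivatives along $q(u_i)$, $q'(u_i)$ and a vector $w$ with $\det(q,q',w)=1$. This does not change the determinant. The first two rows become three times the value of the restricted cubic, and its derivative. Take a basis of cubics that starts with $F$. Direct differentiation gives $\nabla F(q)=q\times q'$, so the column of $F$ has a single non-zero entry, $\nabla F\cdot w=1$. Up to a constant, the complementary minor is \eqref{frob} divided by $v_1-v_2$, in the limit $v_1,v_2\to u_i$. This is the stated formula.
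\end{proof}

Thus $\mathbf q(u)\in\UU$ whenever $e^{\alpha(u)}\ne1$ for all roots. Lemma \ref{det} and \eqref{hij} give
\begin{equation}\label{trig}
\mathbf q^*\Omega=\Omega^{\rm tr}-\sum_{i<j}\theta_i\theta_j\dl s(u_i-u_j),\qquad
\Omega^{\rm tr}:=\sum_{\alpha\in R_+}h_\alpha\dl s(\alpha(u)).
\end{equation}
The class of $\mathbf q(u)$ in $M_n$ is a rational function of $(e^{u_1},\dots,e^{u_n})$, and this map is \emph{dominant}. Indeed, eight general points are base points of a general pencil of cubics. Such a pencil has irreducible nodal members, smooth at the base points, and all irreducible nodal cubics are projectively equivalent. By (i), it is therefore enough to prove (ii) and (iii) for $\Omega^{\rm tr}$.

\subsubsection{Step 3. Integrability and Cremona invariance}

Let $\omega_\alpha=\omega_{-\alpha}=\frac12\coth(\alpha/2)\,d\alpha$. For roots with $\alpha+\beta+\gamma=0$, put $k_{\alpha\beta}=V_\alpha V_\beta V_\gamma\,(E_\gamma,[E_\alpha,E_\beta])$. This is invariant under cyclic permutations of $\alpha,\beta,\gamma$. Summing over all such ordered triples,
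\[
\mathcal K(\Omega^{\rm tr})=-\sum k_{\alpha\beta}\,\omega_\alpha\wedge\omega_\beta
=-\frac13\sum k_{\alpha\beta}\,(\omega_\alpha\wedge\omega_\beta+\omega_\beta\wedge\omega_\gamma+\omega_\gamma\wedge\omega_\alpha)
=\frac1{12}\sum k_{\alpha\beta}\,d\alpha\wedge d\beta .
\]
Here we used $d\alpha\wedge d\beta=d\beta\wedge d\gamma=d\gamma\wedge d\alpha$, and the identity $\coth a\coth b+\coth b\coth c+\coth c\coth a=-1$ for $a+b+c=0$. On $X,Y\in\lt$, the last $2$-form takes the value $\frac16(V,[[X,V],[Y,V]])$; the terms of the latter with $\beta=-\alpha$ cancel in pairs. By \eqref{min},
\[
(V,[[X,V],[Y,V]])=([V,[X,V]],[Y,V])=2\theta(X)\,(V,[Y,V])=0 .
\]
This proves (ii).

The form $\Omega^{\rm tr}$ is $W$-invariant, so (iii) follows if $u\mapsto[\mathbf q(u)]\in M_n$ is $W$-equivariant. This is clear for permutations. Put $\varsigma=u_1+u_2+u_3$. By \eqref{frob}, the components of the quadratic transformation restrict to the cubic, up to constants and a common factor, as
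\[
s(v-u_i)\,s(v+u_i+u_j)\,s(v+u_i+u_k),\qquad\{i,j,k\}=\{1,2,3\}.
\]
These are linear forms in $q(v+\varsigma/3)$. The line $p_jp_k$ is contracted to the image of $v=-u_j-u_k$. Hence the new points have parameters $u_i-2\varsigma/3$ for $i\le3$, and $u_i+\varsigma/3$ for $i>3$. This is the reflection of $u$ in the root $e_0-e_1-e_2-e_3$. \qed

\section{Coalescing eigenvalues and the Painlev\'e property}\label{S3}

Fix $p^0\in M_n$, and let $\widetilde M_n$ be the universal covering based at $p^0$. Let $V(p;V^0)$ be the solution of \eqref{main} on $M_n$ with $V(p^0)=V^0\in\OO$. For a $T$-invariant polynomial $f$ on $\g$, put
\[
\hat f(p,V^0)=f(V(p;V^0)).
\]
This function is holomorphic near $\{p^0\}\times\OO$.

\begin{theorem}\label{T2}
The function $\hat f$ extends meromorphically to $\widetilde M_n\times\OO$. In particular, for every $V^0\in\OO$, the function $p\mapsto f(V(p;V^0))$ is meromorphic on $\widetilde M_n$.
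\end{theorem}

The second assertion follows from the first, because $\hat f$ is holomorphic at $(p^0,V^0)$, so that $\widetilde M_n\times\{V^0\}$ is not contained in the polar set.

\subsection{Proof of Theorem \ref{T2}}

\subsubsection{Step 1. From a representation of $\g$ to a system of residues}

Let $\omega_\alpha=\omega_{-\alpha}$ be arbitrary $1$-forms along a path. Let $V$ solve $dV=[B,V]$, where $B=\sum_{\alpha\in R}\omega_\alpha V_\alpha E_\alpha$. Take a representation $\rho$, with projectors $\Pi_\mu$ onto its weight spaces. Let $d\Psi=\rho(B)\Psi$, with $\Psi=I$ at the initial point. Then $\rho(V)=\Psi N\Psi^{-1}$, where $N=\rho(V^0)$. On the fixed space $L=\operatorname{im}N$, define
\[
A_\mu=-N\,\Psi^{-1}\Pi_\mu\Psi\big|_L .
\]

\begin{lemma}\label{res}
We have $\sum_\mu A_\mu=-N|_L$, and
\begin{equation}\label{dA}
dA_\mu=\sum_{\nu\ne\mu}\omega_{\mu-\nu}\,[A_\nu,A_\mu],\qquad
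\tr(A_{\mu_1}\cdots A_{\mu_k})=(-1)^k\tr\bigl(\rho(V)\Pi_{\mu_1}\cdots\rho(V)\Pi_{\mu_k}\bigr).
\end{equation}
If $\mu\neq\nu$ and $\mu-\nu$ is not a root, then $A_\mu A_\nu=0$, and $\omega_{\mu-\nu}$ may be chosen at will.
\end{lemma}

\begin{proof}
For $\mu\ne\nu$, the block $\Pi_\mu\rho(V)\Pi_\nu$ vanishes unless $\mu-\nu$ is a root. This gives the last assertion, and also $\rho(B)=\sum_{\mu\ne\nu}\omega_{\mu-\nu}\Pi_\mu\rho(V)\Pi_\nu$. Hence $P_\mu=\Psi^{-1}\Pi_\mu\Psi$ satisfies
\[
dP_\mu=\sum_{\nu\ne\mu}\omega_{\mu-\nu}(P_\mu NP_\nu-P_\nu NP_\mu).
\]
Multiply on the left by $-N$ to get the first formula. The second holds because the product has its image in $L$.
\end{proof}

Take $\rho=\ad$, with weights $\mu\in R\cup\{0\}$. For roots with $\alpha+\beta+\gamma=0$, put $c_{\alpha\beta\gamma}=V_\alpha V_\beta V_\gamma$. The traces in \eqref{dA} can be computed on $\lt$, where the operators have rank at most one. If $[E_\beta,E_\alpha]=\kappa E_{-\gamma}$, so that $\kappa\ne0$, we find
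\begin{equation}\label{traces}
\tr(A_0A_\alpha)=2h_\alpha,\qquad\tr(A_0A_{\alpha+\beta}A_\alpha)=-\kappa\,c_{\alpha\beta\gamma}.
\end{equation}

\begin{lemma}\label{gen}
Every $T$-invariant polynomial on $\g$ is a polynomial in $\theta$, the $h_\alpha$ and the $c_{\alpha\beta\gamma}$, divided by a monomial in the $h_\alpha$.
\end{lemma}

\begin{proof}
Consider the Laurent monomials in the $V_\alpha$, modulo those in the $h_\alpha$ and $c_{\alpha\beta\gamma}$. In this quotient $V_{-\alpha}=V_\alpha^{-1}$ and $V_{\alpha+\beta}=V_\alpha V_\beta$. So every class is a monomial in the simple root coordinates, and a $T$-invariant class is trivial. Finally, $c_{\alpha\beta\gamma}\,c_{-\alpha,-\beta,-\gamma}=h_\alpha h_\beta h_\gamma$.
\end{proof}

\subsubsection{Step 2. From $\Omega^{\rm tr}$ to the Schlesinger equations}

Let $V$ solve the system of $\Omega^{\rm tr}$, and keep $\rho=\ad$. Put $t_\mu=e^{\mu(u)}$, and assume that the $t_\mu$ are pairwise distinct. For all $\mu\ne\nu$ we may take
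\[
\omega_{\mu-\nu}=\dl(t_\mu-t_\nu)-\tfrac12\dl t_\mu-\tfrac12\dl t_\nu .
\]
Define $A_*=\frac12N|_L=-\frac12\sum A_\nu$ and $\Theta=-\frac12\sum A_\nu\dl t_\nu$. Then \eqref{dA} reads
\begin{equation}\label{S1}
dA_\mu=\sum_{\nu\ne\mu}[A_\nu,A_\mu]\dl(t_\mu-t_\nu)+[A_*,A_\mu]\dl t_\mu+[\Theta,A_\mu].
\end{equation}
We claim that $[\Theta,A_*]=0$. We have $\Theta=\frac12N\ad Z|_L$, with $Z=\Psi^{-1}(du)\in\g$. By \eqref{min}, $N^3=0$. Therefore
\[
0=\ad(N^3Z)=3\bigl(N(\ad Z)N^2-N^2(\ad Z)N\bigr),
\]
which says that $N\ad Z$ and $N$ commute on $L=\operatorname{im}N$. As $A_*$ is constant, the claim gives
\begin{equation}\label{S2e}
dA_*=0=\sum_\nu[A_\nu,A_*]\dl t_\nu+[\Theta,A_*].
\end{equation}
Along any path, the terms with $\Theta$ in \eqref{S1} and \eqref{S2e} are removed by a common conjugation. What remains is the Schlesinger system \eqref{schl}, with poles at the $t_\mu$ and at $t_*=0$.

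By \eqref{traces}, $h_\alpha$ and $c_{\alpha\beta\gamma}$ are thus constant multiples of traces of products of the residues of a solution of \eqref{schl}. Write $V^0=\Ad_gV^1$, with $V^1$ fixed and $g\in G$. Conjugation by $g$ identifies $L$ with a fixed space, and the initial residues are then holomorphic in $g$.

\subsubsection{Step 3. Meromorphy away from the coalescences}

The set of $e^u\in(\C^*)^n$ with pairwise distinct $t_\mu$ dominates $M_n$. So it contains an irreducible subvariety $Y$ which is a finite unramified covering of a Zariski open set $M^\circ\subset M_n$: take the closure of a closed point of the generic fibre, and shrink.

Suppose first that $p^0\in M^\circ$. The universal covering $\widetilde M^\circ$ is also that of $Y$, so it maps to the universal covering of the configuration space of the poles. By Theorem \ref{T1}(i), \eqref{trig}, Step 2 and Lemma \ref{A1}, the functions $\hat h_\alpha$ and $\hat c_{\alpha\beta\gamma}$ extend meromorphically to $\widetilde M^\circ\times G$. They are invariant under the stabilizer of $V^1$ near $p^0$, hence everywhere, so they descend to $\widetilde M^\circ\times\OO$. No $h_\alpha$ vanishes identically on $\OO$, and $\theta$ is constant along solutions. By Lemma \ref{gen}, $\hat f$ is meromorphic on $\widetilde M^\circ\times\OO$.

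\subsubsection{Step 4. Removal of the spurious singularities}

Let $D\subset\widetilde M_n$ be the preimage of $M_n\setminus M^\circ$. The complement of $D$ is connected, with universal covering $\widetilde M^\circ$. Put $\OO_\delta=\{V^0\in\OO:|V^0|<\delta\}$, a non-empty open set. System \eqref{main} is quadratic in $V$, and its coefficients are holomorphic on all of $\widetilde M_n$. So, given a compact family of paths, the solutions with $V^0\in\OO_\delta$ are holomorphic along all these paths, provided $\delta$ is small.

Take a loop in $\widetilde M_n\setminus D$, and contract it in $\widetilde M_n$. By Frobenius integrability, continuation along the loop does not change $\hat f$ when $V^0\in\OO_\delta$ and $\delta$ is small. Since $\OO$ is connected, it does not change $\hat f$ at all. Hence $\hat f$ is single-valued and meromorphic on $(\widetilde M_n\setminus D)\times\OO$.

For the same reason, each point of $D$ has a neighbourhood $B$ such that $\hat f$ extends holomorphically to $B\times\OO_\delta$ for some $\delta$. The union of these open sets meets every irreducible component of $D\times\OO$. By Lemma \ref{A2}, $\hat f$ is meromorphic on $\widetilde M_n\times\OO$.

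Finally, let $p^0\notin M^\circ$, and let $\OO'$ be a relatively compact open subset of $\OO$. If $p^1\in M^\circ$ is close to $p^0$, then $V^0\mapsto V(p^1;V^0)$ is an open holomorphic embedding of $\OO'$ in $\OO$. The result for the base point $p^1$ gives the extension to $\widetilde M_n\times\OO'$. These extensions agree on overlaps. \qed

\begin{remark}
The $t_\mu$ are the eigenvalues of $e^{\ad u}$. On a hypersurface $t_\mu=t_\nu$ with $\mu-\nu$ not proportional to a root, they coalesce although the system is regular. The block of $\ad V$ joining the two eigenspaces vanishes, which is the situation of \cite{CDG}. Step 4 replaces the asymptotic analysis made there, and needs no hypothesis on resonances.
\end{remark}

\section{Irreducibility of the general solution}\label{S4}

The torus $T$ acts freely on the open subset of $\OO$ where no $V_\alpha$ vanishes. Let $\PP$ be the quotient. The moment map $\theta:\PP\to\lt$ is a submersion, and its fibres $\PP_\theta$ are symplectic of dimension $2r=\dim\OO-2n$.

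For $k\ge0$, let $\JJ_k$ be the variety of $k$-jets at $0$ of local symplectic isomorphisms from $\C^{2r}$ to the fibres $\PP_\theta$. It is a principal bundle over $\PP$ with connected group, so it is irreducible. Hamiltonian vector fields lift to $\JJ_k$, and we keep the notation $\xi_f$ for the lifts. In this way \eqref{main} is prolonged to $M_n\times\JJ_k$. The prolongation consists of \eqref{main} and its variational equations up to order $k$.

\begin{theorem}\label{T3}
For every $k\geq 0$, every rational first integral of the prolonged system on $M_n\times\JJ_k$ is algebraic over $\C(\theta)$.
\end{theorem}

\begin{corollary}\label{C3}
Let $\theta$ lie outside a countable union of proper subvarieties of $\lt$. Then a very general solution with parameter $\theta$ generates a field of transcendence degree $2r$ over $\C(M_n)$. Moreover, the system preserves no algebraic field of subspaces of $T\PP_\theta$ of dimension strictly between $0$ and $2r$, even if the field is multivalued and depends on $p$.
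\end{corollary}

\begin{proof}
For an algebraic foliation, the Zariski closure of a very general leaf has codimension equal to the transcendence degree of the field of rational first integrals \cite{Bon}. So a very general leaf in $M_n\times\JJ_k$ is dense in a component of a fibre of $\theta$. The case $k=0$ is the first assertion. An invariant field of subspaces, read in a symplectic frame, gives a finite subset of a Grassmannian that is constant along the leaves in $M_n\times\JJ_1$. By density, this subset is independent of the frame, hence $Sp_{2r}$-invariant. This is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

In Steps 1--3 we prove the following lemma.

\begin{lemma}\label{key}
A rational function $K$ on $\JJ_k$ with $\xi_{h_\alpha}K=0$ for all $\alpha\in R$ is algebraic over $\C(\theta)$.
\end{lemma}

\subsubsection{Step 1. The brackets of the $h_\alpha$}

If $\alpha+\beta+\gamma=0$, then $\alpha-\beta$ is not a root, and
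\begin{equation}\label{br}
\{h_\alpha,h_\beta\}=\kappa\,c_{\alpha\beta\gamma}+\kappa'\,c_{-\alpha,-\beta,-\gamma},\qquad\kappa\kappa'\ne0 .
\end{equation}
This does not vanish identically on $\OO$. Indeed, the highest root is a fundamental weight, so the coordinate ring of $\overline\OO$ is factorial \cite{VP}. The $V_\alpha$ have degree one, hence are pairwise non-associated primes, and the two monomials in \eqref{br} are not proportional.

The product of these monomials is $h_\alpha h_\beta h_\gamma$. So each of them is algebraic over the field generated by the $h$'s and their brackets. By Lemma \ref{gen}, at a general point $v\in\PP$ the differentials of the $h_\alpha$ and of the $\{h_\alpha,h_\beta\}$ span $\mathcal T^*:=T_v^*\PP_\theta$. We fix such a $v$, at which moreover no bracket \eqref{br} vanishes, and a general frame $\varphi\in\JJ_k$ above it.

\subsubsection{Step 2. From $h_\alpha$ to its square root}

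Let $V^{(\alpha)}$ be the orthogonal projection of $V$ onto $\langle E_\alpha,H_\alpha,E_{-\alpha}\rangle\cong\mathfrak{sl}_2$. Its eigenvalues are $\pm\sigma_\alpha$, where
\[
\sigma_\alpha^2=h_\alpha+\tfrac14\theta(H_\alpha)^2 .
\]
By Step 1, $h_\alpha$ is not a function of $\theta$, so we may assume $\sigma_\alpha(v)\ne0$. The flow of $\sigma_\alpha$ keeps $V^{(\alpha)}$ fixed. At time $\tau$ it is
\[
V\longmapsto\exp\bigl(\tau\ad V^{(\alpha)}/2\sigma_\alpha\bigr)V .
\]
Since $V^{(\alpha)}/\sigma_\alpha$ is conjugate to $H_\alpha$, this is a Laurent polynomial in $w=e^{\tau/2}$. Denote the map by $a_w$.

We claim that $\xi_{\sigma_\alpha}K=0$. Put $\sigma^0=\sigma_\alpha(v)$. On $\PP_\theta$,
\[
h_\alpha=2\sigma^0\sigma_\alpha+(\sigma_\alpha-\sigma^0)^2+\text{const},
\]
and the two summands Poisson commute. The flow $b_\tau$ of the second one fixes $v$, and its generator has nilpotent linear part. So $b_\tau\varphi$ is polynomial in $\tau$, and $K(a_wb_\tau\varphi)$ is a rational function of $(w,\tau)$. By hypothesis it is constant on the curve $w=e^{\sigma^0\tau}$. This curve is Zariski dense, so the function is constant. Thus $\xi_{\sigma_\alpha}K$ vanishes at the general point $\varphi$, and therefore identically.

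\subsubsection{Step 3. The Lie algebra that annihilates $K$}

Let $\mathfrak L$ be the Poisson Lie algebra of germs $f$ at $v\in\PP_\theta$ such that $\xi_fK=0$ above a neighbourhood of $v$. It contains the constants, the $\sigma_\alpha$ and the $\sigma_\alpha^2$. Let $\mathfrak L_j\subset\operatorname{Sym}^j\mathcal T^*$ be the space of terms of degree $j$ of those $f\in\mathfrak L$ that vanish to order at least $j$ at $v$. Then $\{\mathfrak L_i,\mathfrak L_j\}\subset\mathfrak L_{i+j-2}$. We show that $\mathfrak L_j=\operatorname{Sym}^j\mathcal T^*$ for all $j$. For $j=1$ this is Step 1.

\emph{The case $j=2$.} Let $\Phi_\alpha^\tau$ be the flow of $h_\alpha$, which preserves $K$. For small $\tau$, both $f=\sigma_\beta\circ\Phi_\alpha^\tau$ and $f^2$ belong to $\mathfrak L$. Hence $\ell^2\in\mathfrak L_2$ for $\ell=df(v)$. These covectors $\ell$ span $\mathcal T^*$, because their span contains $d\sigma_\beta$ and, by differentiation in $\tau$, $d\{h_\alpha,\sigma_\beta\}$.

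Join two such covectors if their bracket is non-zero. The resulting graph is connected. Indeed, $d\sigma_\alpha$ is joined to $d\sigma_\beta$ whenever $\alpha+\beta\in R$, the root system is irreducible, and every $\ell$ is close to some $d\sigma_\beta$. If $\ell$ and $\ell'$ are joined, then $\ell\ell'\in\mathfrak L_2$, since $\{\ell^2,\ell'^2\}=4\{\ell,\ell'\}\ell\ell'$. If moreover $\ell_0\ell\in\mathfrak L_2$, then
\[
\{\ell_0\ell,\ell'^2\}=2\{\ell,\ell'\}\,\ell_0\ell'+2\{\ell_0,\ell'\}\,\ell\ell'
\]
shows that $\ell_0\ell'\in\mathfrak L_2$. By induction along paths in the graph, $\mathfrak L_2$ contains all products. So $\mathfrak L_2=\operatorname{Sym}^2\mathcal T^*\cong\mathfrak{sp}_{2r}$.

\emph{The case $j\geq3$.} Let $y=\sigma_\alpha-\sigma_\alpha(v)$, and choose $\beta$ with $\alpha+\beta\in R$. Then $\mathfrak L$ contains
\[
(\xi_{y^2})^j\,h_\beta=(2y)^j\,(\xi_y)^jh_\beta .
\]
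Along the trajectory of $\xi_y$ through $v$, the function $h_\beta$ is a non-constant Laurent polynomial in $e^{\tau/2}$. It is therefore not a polynomial in $\tau$, and $(\xi_y)^jh_\beta(v)\ne0$ for infinitely many $j$. For these $j$, $\mathfrak L_j$ is a non-zero submodule of the irreducible $\mathfrak{sp}_{2r}$-module $\operatorname{Sym}^j\mathcal T^*$, so it is the whole module. Brackets with $\mathfrak L_1$ give the same for all smaller $j$.

Consequently every $(k+1)$-jet at $v$ is the jet of an element of $\mathfrak L$. The corresponding lifted fields span the tangent space at $\varphi$ to the fibre of $\theta:\JJ_k\to\lt$. So $dK$ vanishes along the fibres of $\theta$, and Lemma \ref{key} follows.

\subsubsection{Step 4. Expansion at $V=0$}

Let $I$ be a rational first integral. By Theorem \ref{T1}(i) we may regard it as a function on $\UU\times\JJ_k$. The map $V\mapsto\epsilon^2V$ multiplies the symplectic form by $\epsilon^2$. It lifts to an action $S_\epsilon$ of $\C^*$ on $\JJ_k$, which sends $\varphi(\cdot)$ to $\epsilon^2\varphi(\cdot/\epsilon)$. Since $h_\alpha$ is quadratic, $(\xi_{h_\alpha}I)\circ S_\epsilon=\epsilon^2\xi_{h_\alpha}(I\circ S_\epsilon)$.

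Expand $I\circ S_\epsilon=\sum_{j\ge j_0}\epsilon^jI_j$, where the $I_j$ are rational on $\UU\times\JJ_k$. The condition that $I$ be a first integral becomes
\begin{equation}\label{rec}
d_pI_j=-\sum_{\alpha\in R^>}(\xi_{h_\alpha}I_{j-2})\dl\Delta_\alpha .
\end{equation}
By Lemma \ref{det}, $\Delta_\alpha$ is the only one of the determinants that vanishes at a general point of the hyperplane $\alpha(u)=0$. So the $\Delta_\alpha$ are multiplicatively independent modulo constants. Taking residues, no non-zero constant linear combination of the $\dl\Delta_\alpha$ is the differential of a rational function.

Suppose that all $\xi_{h_\alpha}$ annihilate $I_i$ for $i<j$. By \eqref{rec}, $I_j$ is independent of $p$. Then \eqref{rec} with index $j+2$ gives $\xi_{h_\alpha}I_j=0$ for $\alpha\in R^>$, and \eqref{hij} gives the same for the remaining roots. By induction and Lemma \ref{key}, every $I_j$ is independent of $p$ and locally constant on the fibres of $\theta$. The same then holds for $I$. \qed

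\section{Particular solutions and the irregular system}\label{S5}

\subsection{PVI and the Garnier systems}

The roots $\pm(e_j-e_k)$ and $\pm(e_0-e_1-e_j-e_k)$, with $2\le j<k\le n$, form a subsystem of type $D_{n-1}$. They are the $\pm\varepsilon_j\pm\varepsilon_k$, where $\varepsilon_j=\frac12(e_0-e_1)-e_j$. The minimal orbit $\OO'$ of the corresponding subalgebra $\mathfrak{so}_{2n-2}$ is contained in $\OO$, and is preserved by \eqref{main}. Choose local representatives $p_1=(0,0,1)$ and $p_j=(1,t_j,*)$, so that $t_j$ is the slope of the line $p_1p_j$.

\begin{proposition}\label{garnier}
A solution of \eqref{main} in $\OO'$ determines a solution $\mathcal A_2,\dots,\mathcal A_n\in\mathfrak{sl}_2$ of \eqref{schl}, with poles $t_2,\dots,t_n$ and $\sum\mathcal A_j=0$. Up to conjugation, every such solution whose residues are not all proportional arises in this way.
\end{proposition}

\begin{proof}
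We have $\omega_{\varepsilon_j+\varepsilon_k}=\dl(t_j-t_k)$ and $\omega_{\varepsilon_j-\varepsilon_k}=0$. Apply Lemma \ref{res} to the vector representation of $\mathfrak{so}_{2n-2}$, with scalar product $\langle\,,\rangle$. The orbit $\OO'$ consists of the $N$ of rank two with $N^2=0$. So $L$ is a plane, and $\sum A_\mu=0$. This plane has the symplectic form $\varpi(Nx,Nx')=\langle x,Nx'\rangle$. Let $f_{\pm j}$ be weight vectors with $\langle f_j,f_{-j}\rangle=1$, and put $\psi_{\pm j}=N\Psi^{-1}f_{\pm j}$. Then
\[
A_{\pm\varepsilon_j}=-\varpi(\psi_{\mp j},\cdot)\,\psi_{\pm j}.
\]
These two matrices differ by a scalar, so they have the same traceless part $\mathcal A_j$. Now \eqref{dA} is \eqref{schl}.

Conversely, every traceless matrix is the traceless part of some $-\varpi(\psi_{-j},\cdot)\psi_j$. Given initial residues, define $N$ by $\langle f_a,Nf_b\rangle=\varpi(\psi_a,\psi_b)$. It has rank two if the residues are not all proportional, and $\sum\mathcal A_j=0$ gives $N^2=0$.
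\end{proof}

If only four indices $j$ are kept, we obtain PVI, and $x$ is the cross-ratio of four lines through $p_1$. The cross-ratios of lines through the $p_i$ give coordinates on $M_n$, so none of the $2n-8$ times is redundant.

For $n=5$, the same computation applies to $\g=\mathfrak{so}_{10}$ itself and to the form $\Omega^{\rm tr}$. Since $s(a-b)s(a+b)=2\cosh a-2\cosh b$, it gives the $\mathfrak{sl}_2$ Schlesinger system with five poles. Thus \eqref{main} is then the Garnier system in two variables.

\subsection{Points on a cuspidal cubic}

\begin{proposition}\label{cusp}
Let $p_i=(1,u_i,u_i^3)$, where $\alpha(u)\ne0$ for all roots. Then $\Omega\equiv\sum_{\alpha\in R_+}h_\alpha\dl\alpha(u)$. Modulo $T$, system \eqref{main} therefore becomes the isomonodromy condition \eqref{boalch} of the irregular system \eqref{irr}, with $U=u$.
\end{proposition}

\begin{proof}
There is a matrix $g_\delta$, whose determinant is a constant times $\delta^{-4}$, such that
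\[
g_\delta\,q(\delta v)=\bigl(\cosh(\delta v/2),\ s(\delta v)/\delta,\ s(\delta v)^3/\delta^3\bigr).
\]
This tends to $(1,v,v^3)$ as $\delta\to0$. We have $1+\sum_{1\le i<j}m_im_j=4m_0^2$. So \eqref{weight} and Lemma \ref{det} show that $\Delta_\alpha(p)$ is a non-zero multiple of $\alpha(u)\prod_{i<j}(u_i-u_j)^{m_im_j}$. We conclude by \eqref{hij}.
\end{proof}

Up to scaling, \eqref{boalch} has $n-1$ times, whereas $M_n$ has dimension $2n-8$. For $n=6$, the map $u\mapsto[p]$ is the quotient by scaling and by the gradient of the quintic $W$-invariant \cite[Theorem 3.5]{CvGL}. Combining this with Theorem \ref{T1}(i), we obtain a hidden invariance of the irregular system.

\begin{corollary}
Let $\g=E_6$, and let $V(u)\in\OO$ be an isomonodromic deformation of \eqref{irr}. Then every $T$-invariant function of $V(u)$ is constant along the gradient of the quintic invariant. Locally, it depends only on the marked cubic surface determined by $u$.
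\end{corollary}

For $n=6,7$ the cuspidal configurations dominate $M_n$ \cite{CvGL}. So the $T$-invariant functions of the Stokes data of \cite{Boa} are local first integrals of \eqref{main}, as they are for PVI in \cite{DG}. For $n=8$ these configurations lie in a hypersurface of $M_8$, and \eqref{main} extends \eqref{boalch} off that hypersurface.

\begin{remark}
For $n=5,6,7,8$, the numbers $r=2,5,10,21$ and $\dim M_n=2,4,6,8$ are the ranks and the numbers of non-abelian gauge factors of the smallest affine quiver theories of types $D_5,E_6,E_7,E_8$ in \cite{NP}. This suggests that \eqref{main} is the Painlev\'e equation of those theories. We do not prove such a correspondence here.
\end{remark}

\appendix
\section{Appendix}

The first lemma is the theorem of Malgrange and Miwa \cite{Mal,Miw}. We recall why parameters can be carried along in Malgrange's proof.

\begin{lemma}\label{A1}
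Let $\mathcal C$ be the universal covering of the space of $m$ distinct ordered points of $\C$, based at $t^0$. Let the initial values $A_j(t^0)$ of \eqref{schl} depend holomorphically on a point of a connected complex manifold $\mathcal Z$. Then the solution extends meromorphically to $\mathcal C\times\mathcal Z$.
\end{lemma}

\begin{proof}
Consider the initial connection $d-\sum A_j(t^0)\dl(\lambda-t_j^0)$. Since $\mathcal C$ is contractible, it extends to a flat bundle on the complement in $\mathbb P^1\times\mathcal C$ of the hypersurfaces $\lambda=t_j$ and $\lambda=\infty$. This bundle depends holomorphically on $\mathcal Z$, because the monodromy matrices do.

On a punctured tubular neighbourhood of $\lambda=t_j$, there is a unique flat isomorphism, equal to the identity at $t^0$, with the pull-back of the initial connection by $\lambda-t_j+t_j^0$. At infinity we use the pull-back by $\lambda$. These isomorphisms are holomorphic on $\mathcal Z$. They extend the bundle to $\mathbb P^1\times\mathcal C\times\mathcal Z$, with a logarithmic connection along $\mathbb P^1\times\mathcal C$ and a frame at infinity.

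The bundle is trivial on the lines over $t^0$. By Malgrange's theorem on families of bundles on $\mathbb P^1$ (\cite{Mal}; \cite[Ch.~I, \S5]{Sab}), it is trivial on all lines outside a hypersurface of $\mathcal C\times\mathcal Z$, and the trivialization extending the frame at infinity is meromorphic along that hypersurface. In this trivialization the connection is $d-\sum A_j\dl(\lambda-t_j)$, and its flatness is \eqref{schl}.
\end{proof}

The second lemma is Levi's extension theorem, in the form of \cite[Theorem 1]{Siu} with target $\mathbb P^1$.

\begin{lemma}\label{A2}
Let $\mathcal X$ be a complex manifold, $D\subset\mathcal X$ a nowhere dense analytic subset, and $B\subset\mathcal X$ an open set meeting every irreducible component of $D$ of codimension one. Then every meromorphic function on $(\mathcal X\setminus D)\cup B$ extends meromorphically to $\mathcal X$.
\end{lemma}

\end{document}
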